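\documentclass[12pt,a4paper]{article}
\usepackage{latexsym,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}

\renewcommand{\proof}{\noindent {\it Proof. }}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}

\begin{document}
\title{Systems of coinciding sums and lower bounds on
the size of sets without unique sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that a nonempty subset of $\mathbb Z_p$ in which no sum of
two elements is represented uniquely has
$\Omega\left(\frac{\log^2 p}{(\log\log\log p)^2}\right)$ elements.
Up to the triple logarithm, this matches the known construction of
size $O(\log^2 p)$. The bound follows from a statement about arbitrary
abelian groups: among $n$ elements without unique sums there are two
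whose difference has order at most $\exp(O(\sqrt n\log\log n))$.
\end{abstract}


\section{Introduction}

Let $A$ be a finite subset of an abelian group. An element of $A+A$ is
a {\it unique sum} if it equals $a+b$ for exactly one unordered
pair\footnote{The summands $a$ and $b$ are allowed to coincide.} of
elements of $A$. For an odd prime $p$, denote by $m(p)$ the least size
of a nonempty set $A\subset\mathbb Z_p$ without unique sums. To
determine $m(p)$ is Problem~27 in the list of B.~Green~\cite{Gr}.

For differences in place of sums, the answer $\Theta(\log p)$ has been
known since 1976~\cite{St,BDS}. The same methods give
$m(p)=\Omega(\log p)$. B.~Bedert~\cite{Be} showed that sums behave
differently:
$$ m(p)=\Omega\left(\log p\cdot
\frac{\sqrt{\log\log\log p}}{\log\log\log\log p}\right), \qquad
m(p)=O(\log^2p). $$
We also recall recent announcements of the lower bounds
$\Omega(\log p\log\log p)$ and $\Omega((\log p/\log\log p)^2)$, but
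have not been able to check them. We treat the second of these as the
bound to be improved and claim no priority for it.

In this paper we prove that
$$ m(p)=\Omega\left(\frac{\log^2p}{(\log\log\log p)^2}\right). $$
Thus the problem is solved up to the factor $(\log\log\log p)^2$. We do
not remove this factor: whether $m(p)=\Theta(\log^2p)$ is not decided
here.

Our proof shares one tool with the method by which M.~I.~Grinchuk and
I.~S.~Sergeev~\cite{GS} construct thin circulant matrices. They record
the coincidences among the sums $x+y$, $x\in X$, $y\in Y$, as a system
of linear equations, and use its real solutions as a Euclidean model of
the ``rectangle'' $X\times Y$. Many coincidences leave few free
variables, and so there are few such rectangles.

We use this system on two scales. For a small rectangle inside
$A\times A$, the Euclidean model provides a sum whose second
representation has to leave the rectangle. These representations let us
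express all $n$ elements of $A$ through $O(\sqrt n)$ free variables. A
minor of the system for the whole set $A$, written in these variables,
then bounds $p$ from above.

In~\cite{GS} the number of free variables is controlled by inequalities
of Ruzsa's type~\cite{Ru}. In our problem they give only a bound linear
in $n$, since $|A+A|$ may be of order $n^2$. Instead, we declare a few
random elements to be variables and merge those elements whose
differences become expressible. This device comes from lower bounds for
linear codes with three queries, see~\cite{Wo} and also~\cite{DSW}.

Merging at a constant rate (Section~3) takes $O(\log n)$ steps. It
produces coefficients of size $n^{O(1)}$ and gives
$m(p)=\Omega((\log p/\log\log p)^2)$. The main new step is in
Section~4. With the help of a small additional set of variables, for
which large coefficients are affordable, we merge at a doubly
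exponential rate. The coefficients of all other variables then stay
polylogarithmic.

\section{Systems of coinciding sums}

In Sections 2--5, $G$ is an abelian group, $A\subset G$ is a nonempty
set of $n$ elements without unique sums, and $p$ is a positive integer
such that the difference of any two distinct elements of $A$ has order
at least $p$. We do not require $p$ to be prime.

The first lemma connects real linear algebra with orders of elements.

\begin{lemma}\label{cramer}
Let $\varphi:\mathbb Z^d\to G$ be a homomorphism, let
$\rho_1,\ldots,\rho_r$ be linearly independent vectors from its kernel,
and let $\Delta$ be a nonzero $r\times r$ minor of the matrix with these
rows. If $\xi\in\mathbb Z^d$ lies in the real span of
$\rho_1,\ldots,\rho_r$, then $\Delta\cdot\varphi(\xi)=0$.
\end{lemma}

\proof By Cramer's rule, $\Delta\xi$ is an integer combination of the
vectors $\rho_i$. \qed

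The next lemma is a form of the well-known rectification principle,
see~\cite{BDS,BLR,Le}. We prove it by means of the system
from~\cite{GS}.

\begin{lemma}\label{rect}
Let $X,Y\subset A$ be nonempty and $|X|+|Y|<\log_2p$. Then there is a
pair $(x,y)\in X\times Y$ such that no other pair from $X\times Y$ has
the sum $x+y$.
\end{lemma}

\proof Take real unknowns $\alpha_x$, $x\in X$, and $\beta_y$,
$y\in Y$. For any two distinct pairs from $X\times Y$ with $x+y=x'+y'$,
write the equation
$$ \alpha_x+\beta_y=\alpha_{x'}+\beta_{y'}. $$
Every row of this system has Euclidean length 2. By Hadamard's
inequality, its minors are at most $2^{|X|+|Y|}<p$ in absolute value.

The rows belong to the kernel of the homomorphism which sends the unit
vectors of the unknowns $\alpha_x$, $\beta_y$ to $x$, $y$, respectively.
So, by Lemma~\ref{cramer}, the system implies none of the equations
$\alpha_x=\alpha_{x'}$, $x\ne x'$, and $\beta_y=\beta_{y'}$, $y\ne y'$.
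Hence it has a solution in which all $\alpha_x$ are distinct and all
$\beta_y$ are distinct. Choose $x$ with the largest $\alpha_x$ and $y$
with the largest $\beta_y$. \qed

The role of free variables will be played by a list of {\it generators}
$\gamma_1,\ldots,\gamma_d\in G$ with {\it weights}
$w_1,\ldots,w_d\in(0,1]$. For $z\in G$, put
$$ \|z\|=\min\left\{\left.\sum_{i=1}^d w_i|c_i| \;\right|\;
z=\sum_{i=1}^d c_i\gamma_i,\ c_i\in\mathbb Z\right\}, $$
and $\|z\|=\infty$ if $z$ has no such representation. The words
{\it distance} and {\it diameter} refer to $\|z-z'\|$. The triangle
inequality holds, and distances do not increase when generators are
added to the list.

\begin{lemma}\label{det}
If $R\ge1$ and $\|a\|\le R$ for all $a\in A$, then
$p\le\prod_{i=1}^d (4R/w_i)$.
\end{lemma}

\proof Let $\varphi(c_1,\ldots,c_d)=\sum c_i\gamma_i$. For each
$a\in A$, fix a vector $\ell_a\in\mathbb Z^d$ that attains the minimum
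in the definition of $\|a\|$. Each equality $x+y=u+v$ between elements
of $A$ gives a vector
\begin{equation}\label{row}
\ell_x+\ell_y-\ell_u-\ell_v
\end{equation}
from the kernel of $\varphi$. Let $W$ be the real span of these vectors,
and let $\bar\ell_a$ be the image of $\ell_a$ in $\mathbb R^d/W$.

Choose $a$ so that $\bar\ell_a$ is a vertex of the convex hull of all
the images. The sum $a+a$ is not unique, so $a+a=u+v$ for some
$u,v\in A$ with $u\ne a$. Then $2\bar\ell_a=\bar\ell_u+\bar\ell_v$,
whence $\bar\ell_u=\bar\ell_a$. Thus $\ell_u-\ell_a\in W$, while
$\varphi(\ell_u-\ell_a)=u-a\ne0$.

Take a basis of $W$ consisting of vectors~(\ref{row}), and a nonzero
maximal minor $\Delta$ of the matrix with these rows. Let $I$ be the set
of columns of this minor. Lemma~\ref{cramer} gives $|\Delta|\ge p$. If
we multiply the $i$-th column by $w_i$ for all $i$, then the absolute
values in each row sum to at most $4R$. Hence
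$|\Delta|\le\prod_{i\in I}(4R/w_i)$. The factors with $i\notin I$ exceed
1, and the lemma follows. \qed

Taking the elements of $A$ as generators of weight 1, we get $p\le4^n$.
In the next two sections we look for a more economical list.

\section{Exchanges between classes of a partition}

In this section and the next one, we assume that $n$ is sufficiently
large and
\begin{equation}\label{big}
\log_2p>2\sqrt n.
\end{equation}

The {\it diameter of a partition} is the largest diameter of its
classes. A class is {\it small} if it has at most $\sqrt n$ elements.
Let $\cP$ be a partition of $A$ of diameter at most $\delta$, and let
$\cY\subset\cP$ be a family of $N\ge4$ small classes.

For every ordered pair $(X,Y)$ of distinct classes from $\cY$, take the
pair $(x,y)$ given by Lemma~\ref{rect}; the lemma applies
by~(\ref{big}). Since $x+y$ is not a unique sum in $A$, we can fix
$u,v\in A$ such that
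\begin{equation}\label{exch}
x+y=u+v, \qquad (u,v)\notin X\times Y, \qquad (v,u)\notin X\times Y.
\end{equation}
We call this relation the {\it exchange} $(X,Y)$, and we call $u$ and
$v$ its {\it ends}. The names of the two ends may be swapped. There are
$N(N-1)$ exchanges.

Let $\cQ$ be any partition of $A$, and let $k\in\mathbb N$. A class
$Q\in\cQ$ is {\it $k$-heavy for $X$} if at least $N/k$ exchanges
$(X,Y)$, $Y\in\cY$, have an end in $Q$. For each $X$ there are at most
$2k$ such classes. An end of an exchange $(X,Y)$ is
{\it $(\cQ,k)$-heavy} if its class in $\cQ$ is $k$-heavy for $X$, and
{\it $(\cQ,k)$-light} otherwise.

Finally, a class of $\cP$ is {\it linked} if one of its elements is at
distance at most $4\delta$ from an element of another class. Observe
that
\begin{equation}\label{out}
\text{if neither $X$ nor $Y$ is linked, then } u,v\notin X\cup Y.
\end{equation}
Indeed, if $u\in X$, then $v\notin Y$ by~(\ref{exch}), and
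$\|v-y\|=\|x-u\|\le\delta$, so $Y$ is linked. The other three cases are
symmetric.

We first show that linked classes can be merged. Then we give two ways
of bringing classes close to each other, one for heavy ends and one for
light ends.

\begin{lemma}\label{merge}
Suppose that at least $N/16$ classes from $\cY$ are linked. Then $\cP$
can be coarsened to a partition of diameter at most $11\delta$ with at
most $|\cP|-N/32$ classes. At most $31N/32$ of the new classes are
unions of classes from $\cY$.
\end{lemma}

\proof Join two classes by an edge if they contain elements at distance
at most $4\delta$. A minimal set of edges covering all linked classes is
a union of disjoint stars, each with at least two vertices. Merge the
classes of each star. The diameter of the union is at most
$3\delta+2\cdot4\delta=11\delta$.

Let $t\ge N/16$ be the number of linked classes in $\cY$. The total
number of classes decreases by at least $t/2$. At most $N-t+t/2$ new
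classes consist of classes from $\cY$ only. \qed

\begin{lemma}\label{heavy}
Let $k\in\mathbb N$ and $0<w\le\min\{\delta,1\}$. Suppose that at least
$N^2/4$ exchanges have a $(\cP,k)$-heavy end. Then one can add at most
$k$ generators of weight $w$ so that at least $N/16$ classes from $\cY$
become linked.
\end{lemma}

\proof Suppose that fewer than $N/16$ classes from $\cY$ are linked so
far. Then at least $N^2/8$ exchanges $(X,Y)$ have a heavy end, say $u$,
and involve no linked class $X$ or $Y$. To each of them assign the pair
$(X,U)$, where $U\in\cP$ is the class of $u$. There are at most $2kN$
such pairs, so some pair $(X,U)$ is assigned to at least $N/(16k)$
exchanges.

Add the generator $x_0-u_0$ with arbitrary $x_0\in X$, $u_0\in U$. For
each of these exchanges we now have
$$ \|v-y\|=\|x-u\|\le2\delta+w\le3\delta, $$
and $v\notin Y$ by~(\ref{out}). Hence at least $N/(16k)$ further classes
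$Y$ become linked. At most $k$ such steps are needed. \qed

\begin{lemma}\label{light}
Let $\cP$ and $\cQ$ have diameters at most $D$, where $D\ge1$, and let
$|\cQ|=M$. Let $\cE$ be a set of at least $\varepsilon N^2$ exchanges,
in each of which the end $v$ is $(\cQ,k)$-light. Then one can add at
most $k+\lceil M/k\rceil$ generators of weight~$1$ so that, for at least
$\varepsilon N/4$ classes $X$, some exchange $(X,Y)\in\cE$ satisfies
$\|x-u\|\le4D$.
\end{lemma}

\proof We will twice use the inequality
$1-(1-t)^j\ge\frac12\min\{jt,1\}$, where $0\le t\le1$.

Let $e(X,Q)$ be the number of exchanges $(X,Y)\in\cE$ with $v\in Q$. By
assumption, $e(X,Q)<N/k$. Draw $Y_1,\ldots,Y_k$ from $\cY$ uniformly and
independently. Denote by $\cQ_X$ the family of classes from $\cQ$ that
contain the end $v$ of some exchange $(X,Y_i)\in\cE$. Then
$|\cQ_X|\le k$, and the expectation of $\sum_X|\cQ_X|$ equals
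$$ \sum_{X,Q}\left(1-\left(1-\frac{e(X,Q)}N\right)^k\right)\ge
\frac k{2N}\sum_{X,Q}e(X,Q)\ge\frac{\varepsilon kN}2. $$
Fix $Y_1,\ldots,Y_k$ with $\sum_X|\cQ_X|\ge\varepsilon kN/2$.

Now draw $\lceil M/k\rceil$ classes from $\cQ$ uniformly and
independently. The probability that at least one of them belongs to
$\cQ_X$ is at least $|\cQ_X|/(2k)$. So we can fix an outcome in which
this happens for at least $\varepsilon N/4$ classes $X$.

From each class drawn, in either of the two draws, take one element as a
generator. For each of the above classes $X$, there is an exchange
$(X,Y)\in\cE$ with both $y$ and $v$ in drawn classes. For this exchange,
$$ \|x-u\|=\|v-y\|\le2(D+1)\le4D. \qquad\qed $$

Together, these lemmas reduce the number of classes by a constant
factor.

\begin{lemma}\label{slow}
Let $\cP$ be a partition of $A$ into $M\ge2\sqrt n$ classes, of diameter
at most $D$, where $D\ge1$. After adding $O(\sqrt M)$ generators of
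weight~$1$, the set $A$ has a partition into at most $63M/64$ classes,
of diameter at most $11D$.
\end{lemma}

\proof Let $\cY$ consist of all small classes. Fewer than $\sqrt n$
classes are not small, so $N\ge M/2$. Put $\delta=D$ and
$k=\lceil\sqrt M\,\rceil$. By Lemma~\ref{merge}, it suffices to make
$N/16$ classes from $\cY$ linked. Assume that fewer are linked at the
start.

If at least $N^2/4$ exchanges have a $(\cP,k)$-heavy end, apply
Lemma~\ref{heavy}. Otherwise there are at least
$$ N(N-1)-N^2/4-N^2/8\ge N^2/4 $$
exchanges in which both ends are light and neither $X$ nor $Y$ is
linked. In all of them $u\notin X$ by~(\ref{out}). Apply
Lemma~\ref{light} with $\cQ=\cP$ and $\varepsilon=1/4$. \qed

Starting from singletons and repeating Lemma~\ref{slow}, we obtain
$O(\sqrt n)$ generators for which all $\|a\|$ are at most $n^{O(1)}$.
Lemma~\ref{det} then gives $\log p=O(\sqrt n\log n)$. To do better, we
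need fewer steps.

\section{Fast merging of classes}

When $M$ is much less than $n$, we can afford far more than $\sqrt M$
generators. The next theorem uses them to reduce the number of classes
by a large factor, while the diameter still grows only by a constant
factor. We continue to assume~(\ref{big}).

\begin{theorem}\label{fast}
Let $\cQ$ be a partition of $A$ into $M$ classes, of diameter at most
$D$, where $D\ge1$ and $\sqrt n\le M\le n/\ln^8n$. Put $g=(n/M)^{1/8}$.
After adding $O(\sqrt n/\ln n)$ generators of weight at least $n^{-77}$,
the set $A$ has a partition of diameter at most $24D$ into
$$ O\left(M/g+\sqrt n\ln^2n\right) $$
classes.
\end{theorem}

\proof Note that $\ln n\le g\le\sqrt M$. Set
$$ k=\lceil\sqrt M/g\rceil, \qquad K=\lceil\sqrt n/\ln^2n\rceil, \qquad
\eta=n^{-77}. $$

The partition $\cQ$ stays fixed until the end of the proof. All repeated
merging will take place in an auxiliary partition $\cP$, whose diameter
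is so small that its growth does no harm.

For $a\in A$, let $\cB(a)$ be the family of classes from $\cQ$ that
contain an element at distance at most $5D$ from $a$. Call $a$
{\it rich} if $|\cB(a)|\ge g$, or if the classes from $\cB(a)$ contain
at least $K/16$ elements in total. Adding generators can only enlarge
$\cB(a)$, so a rich element remains rich. In the course of the proof,
some elements will also be {\it marked}; initially there are none. A
class of $\cP$ is {\it active} if it contains no rich and no marked
elements.

At the start, $\cP$ consists of singletons and $\delta=\eta$. We proceed
in rounds as long as there are at least four active classes. Each round
will multiply the number of active classes by at most $31/32$, and will
multiply the bound $\delta$ on the diameter of $\cP$ by 1 or 11. So
there will be at most $32\ln n$ rounds, and at all times
$$ \delta\le11^{32\ln n}\eta\le1\le D. $$

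Let us describe a round. Let $\cY$ be the family of active classes and
$N=|\cY|$. If $a\in X\in\cY$, then $X$ is covered by the classes from
$\cB(a)$, and so $|X|<K/16\le\sqrt n$. Thus the active classes are
small, and we can fix the exchanges between them. Consider three cases.

Case A. At least $N^2/4$ exchanges have a $(\cP,K)$-heavy end. Apply
Lemma~\ref{heavy} with the parameter $K$ and the weight $\eta$, and then
coarsen $\cP$ by Lemma~\ref{merge}. A new class can be active only if it
is a union of classes from $\cY$. Hence at most $31N/32$ active classes
remain. We have added at most $K$ generators.

Case B. In at least $N^2/4$ exchanges both ends are $(\cQ,k)$-heavy. For
some $X$, there are at least $N/4$ such exchanges $(X,Y)$. Mark their
elements $y$. At most $3N/4$ active classes remain.

Divide the elements just marked into groups according to the ordered
pair of classes of $\cQ$ that contain $u$ and $v$. There are at most
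$4k^2$ groups. Since $y=u+v-x$ and $x\in X$, each group has diameter at
most $2D+\delta\le3D$.

Case C. Neither of the above holds. Then there is a set $\cE_0$ of at
least $N(N-1)-N^2/2\ge N^2/4$ exchanges in which both ends are
$(\cP,K)$-light and one end, which we name $v$, is $(\cQ,k)$-light. Fix
an element $a_X$ in each class $X\in\cY$. Keeping $\cY$ and $\cE_0$
unchanged, repeat the following step while fewer than $N/16$ of the
elements $a_X$ are rich.

Form a set $\cE$ by deleting two kinds of exchanges $(X,Y)$ from
$\cE_0$. First, delete those for which $a_X$ is rich; there are at most
$N^2/16$ of them. Second, delete those for which $a_X$ is not rich and
$u$ lies in a class from $\cB(a_X)$. For such an $X$, the union of the
classes from $\cB(a_X)$ has fewer than $K/16$ elements, so it meets
fewer than $K/16$ classes of $\cP$. Each of the latter contains the end
$u$ of fewer than $N/K$ exchanges $(X,Y)\in\cE_0$, because these ends
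are $(\cP,K)$-light. Hence at most $N^2/16$ exchanges are of the second
kind, and $|\cE|\ge N^2/8$.

Apply Lemma~\ref{light} to $\cE$. For at least $N/32$ classes $X$ we
obtain an exchange $(X,Y)\in\cE$ with
$$ \|a_X-u\|\le\delta+4D\le5D. $$
For each of these $X$, the family $\cB(a_X)$ had fewer than $g$ members
and has now gained a new one. Therefore the sum
$$ \sum_{X\in\cY}\min\{|\cB(a_X)|,\lceil g\rceil\} $$
has increased by at least $N/32$.

So the step is performed at most $32\lceil g\rceil$ times. After that,
at most $15N/16$ active classes remain. The number of generators added
in this case is $O(g(k+M/k))=O(g^2\sqrt M)$. This completes the
description of a round.

Since $\sqrt M=\sqrt n/g^4$ and $g\ge\ln n$, all the rounds together add
$$ O\left(\left(K+g^2\sqrt M\right)\ln n\right)=O(\sqrt n/\ln n) $$
generators, each of weight $\eta$ or 1.

It remains to construct the required partition. We choose {\it centres}
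of three kinds.

First, take a maximal set of rich elements $a$ with pairwise disjoint
families $\cB(a)$. By the definition of a rich element, this set has at
most $M/g+16n/K$ members. For any rich $b$, the family $\cB(b)$ shares a
class with $\cB(a)$ for one of these centres $a$, and so
$\|a-b\|\le5D+D+5D=11D$.

Second, take one element from each group of marked elements. There are
at most $4k^2\cdot32\ln n=O(M/g)$ groups.

Third, take one element from each of the at most three classes that are
still active.

Every element of an inactive class is within distance $\delta\le D$ of a
rich or marked element. Consequently, every element of $A$ is within
distance $12D$ of a centre. Assign each element to one such centre. This
gives a partition of diameter at most $24D$ into
$O(M/g+\sqrt n\ln^2n)$ classes. \qed

\section{Size of sets without unique sums}

A nonempty set without unique sums has at least three elements, so
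$\ln\ln n$ is positive in the following statement.

\begin{theorem}\label{main}
Let $A$ be a nonempty set of $n$ elements of an abelian group, without
unique sums. Then $A$ contains two distinct elements whose difference
has order at most $\exp\left(O(\sqrt n\ln\ln n)\right)$. The implied
constant is absolute.
\end{theorem}

\proof We have to show that $\ln p=O(\sqrt n\ln\ln n)$ for any $p$ as in
Section~2. Since $p\le4^n$, we may assume that $n$ is large. We may also
assume~(\ref{big}), as otherwise there is nothing to prove.

Start with the empty list of generators and the partition into
singletons. Let $M$ denote the current number of classes and $D$ the
current bound on the diameter; initially $M=n$ and $D=1$. We reduce $M$
in three stages.

In the first stage, apply Lemma~\ref{slow} while $M>n/\ln^8n$. This
takes $O(\ln\ln n)$ steps.

Let $C\ge1$ be the constant in the bound on the number of classes in
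Theorem~\ref{fast}. In the second stage, apply that theorem while
$M>2C\sqrt n\ln^2n$. After a step, the new number of classes satisfies
$$ M'\le CM/g+C\sqrt n\ln^2n\le M. $$
Unless the step is the last one of the stage, we have
$C\sqrt n\ln^2n<M'/2$, and so $M'\le2CM/g$. As $g\ge\ln n\ge4C^2$, it
follows that
$$ \frac n{M'}\ge\frac g{2C}\cdot\frac nM\ge
\left(\frac nM\right)^{17/16}. $$
Hence the second stage also takes $O(\ln\ln n)$ steps.

In the third stage, apply Lemma~\ref{slow} while $M\ge2\sqrt n$. Again,
$O(\ln\ln n)$ steps suffice. Finally, add one element of each remaining
class as a generator of weight~1.

Each step multiplies $D$ by at most 24. So at the end all $a\in A$
satisfy
$$ \|a\|\le R=D+1=(\ln n)^{O(1)}. $$
The values of $M$ at the applications of Lemma~\ref{slow} decrease
geometrically. Hence these applications and the final addition give
$O(\sqrt n)$ generators, all of weight~1. The second stage gives
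$O(\sqrt n\ln\ln n/\ln n)$ generators of weight at least $n^{-77}$. By
Lemma~\ref{det},
$$ \ln p\le O(\sqrt n)\cdot\ln(4R)+
O\left(\frac{\sqrt n\ln\ln n}{\ln n}\right)\cdot\ln\left(4Rn^{77}\right)
=O(\sqrt n\ln\ln n). \qquad\qed $$

\section{Corollaries}

Let $p$ be the least prime divisor of the order of a finite abelian
group. Then every nonzero element of the group has order at least $p$.
If $n\le\ln^2p$, then $\ln\ln n=O(\log\log\log p)$. So
Theorem~\ref{main} gives the following bound as $p\to\infty$.

\begin{corol}\label{groups}
Let $G$ be a finite abelian group, and let $p$ be the least prime
divisor of $|G|$. Every nonempty subset of $G$ without unique sums has
$\Omega\left(\frac{\log^2p}{(\log\log\log p)^2}\right)$ elements.
\end{corol}

Such a group contains a copy of $\mathbb Z_p$. By the construction
from~\cite{Be}, the bound is therefore sharp up to a factor
$O((\log\log\log p)^2)$ for every $G$. In particular, we have

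\begin{corol}
There are constants $c_1,c_2>0$ such that, for all sufficiently large
primes $p$,
$$ \frac{c_1\log^2p}{(\log\log\log p)^2}\le m(p)\le c_2\log^2p. $$
\end{corol}

\end{document}
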